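# Exact Weighted Bipartite Matching in Fewer than $\sqrt n$ Streaming Passes

Claude

*Autonomous unpublished manuscript*

## Abstract

We give a streaming algorithm that computes an *exact* maximum weight matching in a bipartite graph with $n$ vertices and polynomially bounded integer weights. For every constant $\delta>0$, it makes $O(n^{10/21+\delta})$ passes and uses $\tilde O(n)$ space. It also runs in the poly-streaming model, where $k$ processors read $k$ edge streams concurrently, using $\tilde O(n+k)$ space. The best previous bound we know of in near-linear space is $n^{3/4+o(1)}$ passes, for unweighted graphs. Even for directed reachability, a special case, the best previous bound we know of is $n^{1/2+o(1)}$.

The algorithm has two parts. A regularized dual method leaves only $O(F)$ vertices unmatched after $\tilde O(\sqrt{n/F})$ passes. The remaining augmenting paths come from a new algorithm for exact directed shortest paths that makes $O(n^{3/7+\delta})$ passes.

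## 1 Introduction

Streaming algorithms can compute matchings in graphs that are far too large to store. Ullah, Ferdous, and Pothen [UFP25] introduced the poly-streaming model and showed that the single-pass $(2+\varepsilon)$-approximation of Paz and Schwartzman [PS19] for *maximum weight matching* (MWM) extends to many concurrent streams. They ask how much further passes can improve the solution. The factor two is now known to be optimal in one pass, even for bipartite graphs [AJX26]. The main remaining question is therefore the number of passes needed for better solutions, and ultimately for an optimal one.

For exact bipartite matching in near-linear space, the known bounds are $\tilde O(\sqrt m)$ passes for weighted graphs with $m$ edges [LSZ23] and $n^{3/4+o(1)}$ passes for unweighted graphs [AJJ+22]. A natural limit for these approaches is $\sqrt n$. It is the iteration count of the best general interior point methods [LS14]. It is also, up to $n^{o(1)}$ factors, the pass count known for finding a *single* augmenting path [JLS19, AJJ+22]. We go below this limit by a polynomial factor.

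**Theorem 1.1.** *For every constant $\delta>0$, there is a randomized algorithm that computes, with high probability, an exact MWM of a bipartite graph with integer weights in $[1,\mathrm{poly}(n)]$. It makes $O(n^{10/21+\delta})$ passes and uses $\tilde O(n)$ space. On $k$ concurrent streams it makes the same number of passes and uses $\tilde O(n+k)$ shared space.*

One ingredient is of independent interest.

**Theorem 1.2.** *For every constant $\delta>0$, exact single-source distances and a shortest path tree in a digraph with integer lengths in $[0,\mathrm{poly}(n)]$ can be computed, with high probability, in $O(n^{3/7+\delta})$ passes. The space bounds are those of Theorem 1.1.*

The first part of the matching algorithm improves a dual solution by steps of growing radius, using only the edges it has stored. The difficulty is that a step may violate edges that are not stored. We add a matrix entropy term to the objective. Its strong concavity forces the endangered edges to have a small vertex cover, so they are cheap to repair. Random per-edge thresholds keep the total number of stored edges at $\tilde O(n)$.

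The second part builds shortcuts by recursive partitioning. We stop the recursion once the graph is covered by clusters of $n^{3/7}$ vertices. These clusters can be read into memory in batches and given the best known offline hopsets. Balancing $\sqrt{n/F}$ against $Fn^{3/7}$ gives $F=n^{1/21}$ and the exponent $10/21$.

Our results concern passes and space. The computation between passes uses exhaustive search, and we claim no useful bound on its running time. Theorem 1.1 does not cover non-bipartite graphs.

**Organization.** Section 2 fixes the model. Section 3 presents the dual method, and Section 4 proves Theorem 1.2. Section 5 combines them, and Section 6 lists open problems. Appendix A discusses related algorithms and the origins of our techniques. Appendix B treats numerical precision.

## 2 The Poly-Streaming Model

**Data Streams.** The edges of a simple graph are divided arbitrarily among $k$ streams. In a pass, each processor reads one stream. The order and the interleaving are arbitrary and may change between passes. The case $k=1$ is the semi-streaming model.

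**Space.** All memory is counted, including scratch space between passes. The notation $\tilde O(\cdot)$ hides polylogarithmic factors, whose degree may depend on $\delta$.

**Concurrency.** In each of our passes, a processor examines an edge using shared data and polylogarithmic scratch space. It may then store the edge, update a minimum, or add the edge to a greedy matching. These updates can be serialized with locks, and any serialization is correct. We therefore describe the algorithms for one stream.

Throughout, $n$ is sufficiently large. "With high probability" (w.h.p.) means with probability at least $1-n^{-c}$ for any desired constant $c$.

## 3 Algorithms for Near-Optimal Potentials

### 3.1 Preliminaries

Let $G=(A\cup B,E)$ have vertex set $V$, costs $c_e\ge0$, and a perfect matching. Let $\mathrm{OPT}$ be the minimum cost of a perfect matching. We write edges as $e=ab$ with $a\in A$ and $b\in B$. For a *potential* $y\in\mathbb R^V$, define
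$$s_y(ab)=c_{ab}+y_a-y_b,\qquad \mathrm{val}(y)=\sum_{b\in B}y_b-\sum_{a\in A}y_a .$$
We call $s_y(e)$ the *slack* of $e$, and we call $y$ *feasible* if all slacks are nonnegative. Every perfect matching $M$ satisfies $c(M)-\mathrm{val}(y)=\sum_{e\in M}s_y(e)$. Hence $\mathrm{val}(y)\le\mathrm{OPT}$ for feasible $y$.

**Proposition 3.1.** *Suppose $1\le F\le n$ and $\mathrm{OPT}\le F$. In $\tilde O(\sqrt{n/F})$ passes and $\tilde O(n)$ space, we can find w.h.p. a feasible potential $\hat y$ and a matching $M$ that leaves at most $6F$ vertices unmatched and satisfies $\sum_{e\in M}s_{\hat y}(e)\le F/10$.*

**Allowances.** Set $J=\lceil2\log_2n\rceil$ and $\sigma=1/(8(J+1))$. A hash function gives each edge a *level* $j_e\in\{0,\dots,J\}$ with $\Pr[j_e\ge j]=2^{-j}$. The levels are $\tilde O(n)$-wise independent, with the degree of independence fixed in Lemma 3.7. The *allowance* of $e$ is
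$$\rho_e=\sigma(J+1-j_e)\in[\sigma,1/8].$$

**States.** The set $\mathcal T$ of *scales* consists of the powers of two from $\tau_0\in(\frac F{200n},\frac F{100n}]$ to $\tau_{\max}\in[\frac{128}\sigma,\frac{256}\sigma)$. A *state* $z$ consists of a vector $y\in[-1,1]^V$ and, for each scale $\tau$, a real positive semidefinite $V\times V$ matrix $X^\tau$ with unit diagonal. The matrices are represented implicitly (Appendix B). The *load* of $ab$ at cost $c'$ is
$$\max_{\tau\in\mathcal T}\Big[\,1-X^\tau_{ab}-\ln\Big(1+\frac{c'+y_a-y_b}{\tau}\Big)\Big],$$
or $+\infty$ if a logarithm is undefined. The load is convex in $z$ and decreasing in $c'$. If it is at most $1/8$, then
$$c'+y_a-y_b\ge-\tau_0/8,\qquad\text{so}\qquad q:=c'+y_a-y_b+\tau_0\ge 7\tau_0/8. \tag{1}$$

**Objective.** Let $S(X)=n\ln n-\operatorname{tr}(X\ln X)$. This function is concave, takes values in $[0,n\ln n]$, and vanishes on the all-ones matrix. We minimize the convex function
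$$f(z)=-\mathrm{val}(y)-\mu\sum_{\tau\in\mathcal T}S(X^\tau),\qquad \mu=\frac{F}{100\,|\mathcal T|\,n\ln n}.$$
The entropy term of $f$ has absolute value at most $F/100$.

### 3.2 The Algorithm

Each vertex has an *offset* $o_v$, which starts at zero and never decreases. The *current cost* of $ab$ is $c_{ab}+o_a+o_b$. When an edge $e$ is stored, we record its current cost as $\tilde c_e$. From then on, $e$ imposes the *constraint* that its load at cost $\tilde c_e$ is at most $\rho_e$. Stored edges are never discarded.

Let $\theta=\sigma/4$ and $p=\Theta(\theta^{-1}\log n)$. Let $r_t=\kappa t$, where $\kappa=\mu/\mathrm{polylog}\,n$ is a power of two fixed in Lemma 3.6. Let $T=\lceil20/\sqrt\kappa\rceil$, so that $\sum_{t\le T}r_t\ge200$.

> **Find-Potential**
>
> Start from the state $z_0$ in which $y=0$ and every matrix is all-ones.
>
> In phase $t=1,\dots,T$, let $y_{t-1}$ be the current potential, and repeat the following $p$ times.
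>
> 1. Find a state $z^*$ that minimizes $f$ subject to the stored constraints and $\|y^*-y_{t-1}\|_\infty\le r_t$. Set $z\leftarrow(1-\theta)z+\theta z^*$.
> 2. *(One pass.)* Call an unstored edge $ab$ *hit* if Step 1 decreased $y_a-y_b$ by more than $\sigma q/4$. Here $q$ is given by (1) at the current cost and the state before Step 1. Compute a maximal matching of hit edges, and add $r_t$ to the offset of every matched vertex.
> 3. *(One pass.)* Estimate the load of each unstored edge at its current cost, to within $\sigma/2$. Store the edge if the estimate exceeds $\rho_e-3\sigma/2$.

The algorithm makes $2pT=\tilde O(\sqrt{n/F})$ passes.

### 3.3 Analyses

Lemmas 3.2–3.6 hold for every assignment of levels when the algorithm is run without a space limit. We omit additive errors of size $n^{-c}$, which Appendix B accounts for. Call a state *admissible* if it satisfies the constraints of all edges stored by the end of the run.

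**Lemma 3.2.** *After Step 2, every edge has load at most $\rho_e$ at its current cost. After Step 3, every unstored edge has load at most $\rho_e-\sigma$. Every iterate is admissible.*

*Proof.* Initially all loads are at most $0\le\rho_e-\sigma$. The stored constraints are convex, so Step 1 preserves them.

Consider an unstored edge. Step 1 changes each matrix entry by at most $2\theta=\sigma/2$, and it changes $y_a-y_b$ by at most $r_t$. If the edge is hit, the offset of one endpoint rises by $r_t$, so no logarithm in its load decreases. If it is not hit, each logarithm decreases by at most $-\ln(1-\sigma/4)\le\sigma/2$. In both cases the load rises by at most $\sigma$. Step 3 then restores the margin.

Finally, current costs only grow. An edge's recorded cost is therefore at least its current cost at earlier times and at most its current cost at later times. The remaining claims follow because load decreases with cost. ∎

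For a state $z$, let $Y_\tau=\operatorname{diag}(e^{iy_v/\tau})$. The *feature vector* $\phi_v(z)$ is the concatenation, over all scales, of row $v$ of $\sqrt{X^\tau}$ and row $v$ of $Y_\tau\sqrt{X^\tau}\,Y_\tau^*$. Each of these rows is a unit vector. The inner products between corresponding rows of $a$ and $b$ are
$$X^\tau_{ab}\qquad\text{and}\qquad X^\tau_{ab}\,e^{i(y_a-y_b)/\tau}. \tag{2}$$
Define $\operatorname{dist}(z,z')^2=\sum_v\|\phi_v(z)-\phi_v(z')\|^2$, and let $\xi=\sigma/320$.

**Lemma 3.3.** *Suppose that $ab$ has load at most $1/8$ in state $z$ at cost $c'$, and that each quantity in (2) differs by at most $\xi$ between $z$ and $z'$. Then the change $\Delta$ in $y_a-y_b$ satisfies $|\Delta|\le\sigma q/4$, and the two loads differ by at most $\sigma$.*

*Proof.* We always have $|\Delta|\le4$, which suffices if $8q>\tau_{\max}$. Otherwise consider any scale $\tau\ge8q$. The load bound gives $X^\tau_{ab}\ge3/4$. Comparing the two quantities in (2) gives $\frac34|e^{i\Delta/\tau}-1|\le2\xi$. So $\Delta/\tau$ is within $5\xi$ of a multiple of $2\pi$.

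At $\tau_{\max}$ this multiple is zero. If it is zero at scale $2\tau$, then $|\Delta|/\tau\le10\xi$, so it is zero at scale $\tau$ too. The smallest scale that is at least $8q$ is at most $16q$. Hence $|\Delta|\le80\xi q=\sigma q/4$.

Each logarithm in the load therefore changes by at most $\sigma/2$, and each matrix entry changes by at most $\xi$. ∎

The next lemma is the reason for the entropy term. It turns a change in the potential into a gain in entropy.

**Lemma 3.4.** *There is a constant $c_1>0$ such that, for all admissible $z$ and $z'$, some admissible $z''$ has $y''=(y+y')/2$ and*
$$f(z'')\le\tfrac12\big(f(z)+f(z')\big)-c_1\mu\operatorname{dist}(z,z')^2 .$$

*Proof.* Fix a scale $\tau$ and drop it from the notation. Let $\bar X=(X+X')/2$, let $U=\operatorname{diag}(e^{i(y_v-y'_v)/\tau})$, and let $\beta=1/256$. Define
$$X''=(1-\beta)\bar X+\tfrac\beta2\,U\bar XU^*+\tfrac\beta2\,U^*\bar XU .$$
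This matrix is real and positive semidefinite, with unit diagonal.

*Admissibility.* For a stored edge $ab$, let $x=(\tilde c_{ab}+y_a-y_b)/\tau$. Define $x'$ likewise, and let $\bar x=(x+x')/2$. Then
$$X''_{ab}=\bar X_{ab}\big(1-\beta+\beta\cos(x-x')\big)\ge\bar X_{ab}-(x-x')^2/512 .$$
If $\bar x\ge7$, the constraint holds at this scale because $\ln8>2$. Otherwise
$$\ln(1+\bar x)-\tfrac12\ln(1+x)-\tfrac12\ln(1+x')\ge\frac{(x-x')^2}{8(1+\bar x)^2}\ge\frac{(x-x')^2}{512},$$
and the constraint follows by averaging the constraints for $z$ and $z'$.

*Entropy.* Suppose $Z=\sum_i\pi_iZ_i$ is a convex combination of positive semidefinite matrices of trace $n$. Then
$$S(Z)-\sum_i\pi_iS(Z_i)=\sum_i\pi_i\operatorname{tr}Z_i(\ln Z_i-\ln Z)\ge\sum_i\pi_i\big\|\sqrt{Z_i}-\sqrt Z\big\|_F^2 .$$
The inequality follows by expanding in the two eigenbases and using $\lambda\ln(\lambda/\nu)-\lambda+\nu\ge(\sqrt\lambda-\sqrt\nu)^2$. Apply this bound to $\bar X$ and then to $X''$. Since $S$ is unitarily invariant, $S(X'')$ exceeds $\frac12(S(X)+S(X'))$ by at least
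$$\tfrac12\|\sqrt X-\sqrt{\bar X}\|_F^2+\tfrac12\|\sqrt{X'}-\sqrt{\bar X}\|_F^2+\tfrac\beta4\|\sqrt{\bar X}-U\sqrt{\bar X}U^*\|_F^2 .$$
This scale contributes $\|\sqrt X-\sqrt{X'}\|_F^2+\|U\sqrt XU^*-\sqrt{X'}\|_F^2$ to $\operatorname{dist}(z,z')^2$. By the triangle inequality, that contribution is at most a constant times the displayed sum. ∎

Let $z_t$ be the state after phase $t$. Define the *slope* $g_t=(f(z_{t-1})-f(z_t))/r_t$ and the total gain $\Gamma=\sum_tr_tg_t=-f(z_T)$. Let $D_t$ be the maximum of $\operatorname{dist}(z,z_{t-1})^2$ over the iterates $z$ of phase $t$.

**Lemma 3.5.**

*(a) Every admissible $z$ with $\|y-y_t\|_\infty\le\varrho$ satisfies $f(z)\ge f(z_t)-\varrho g_t$.*

*(b) We have $g_1\ge\dots\ge g_T\ge0$ and $\sum_tt\,D_t=O(n\log n+\Gamma/\mu)$.*

*Proof.* Within a phase, the values $f(z^*)$ do not decrease, because constraints are only added. Each of them is at most the value of any admissible state in that phase's ball. By convexity, each iteration multiplies the excess of $f(z)$ over the last of these values by at most $1-\theta$. After $p$ iterations the excess is negligible. Thus $z_t$ minimizes $f$ among admissible states in the ball, and $g_t\ge0$.

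For (a), let $\pi=r_t/(r_t+\varrho)$. The state $(1-\pi)z_{t-1}+\pi z$ is admissible and lies in the ball. Hence $f(z_t)\le(1-\pi)f(z_{t-1})+\pi f(z)$, which rearranges to the claim. Applying (a) for phase $t-1$ to $z_t$ gives $g_t\le g_{t-1}$.

Now let $t\ge2$. Let $z$ be the $i$th iterate of phase $t$, and put $\alpha=1-(1-\theta)^i$. Every $z^*$ of this phase has $f(z^*)\le f(z_t)$. Therefore
$$\|y-y_{t-1}\|_\infty\le\alpha r_t\qquad\text{and}\qquad f(z)\le f(z_{t-1})-\alpha r_tg_t .$$
Apply Lemma 3.4 to $z_{t-1}$ and $z$, and bound $f(z'')$ from below by (a):
$$f(z_{t-1})-\tfrac\alpha2r_tg_{t-1}\le f(z'')\le f(z_{t-1})-\tfrac\alpha2r_tg_t-c_1\mu\operatorname{dist}(z,z_{t-1})^2 .$$
Hence $D_t\le r_t(g_{t-1}-g_t)/(2c_1\mu)$. Summation by parts gives
$$\sum_{t\ge2}tD_t\le\frac\kappa{2c_1\mu}\sum_{t\ge2}t^2(g_{t-1}-g_t)\le\frac{2\kappa}{c_1\mu}\sum_tt\,g_t=\frac{2\Gamma}{c_1\mu}.$$
Finally, $D_1\le8n|\mathcal T|$. ∎

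**Lemma 3.6.** *For a suitable $\kappa=\mu/\mathrm{polylog}\,n$, we have $\Gamma\le2F$ and $\sum_vo_v\le F/100$. Offsets are incremented $\tilde O(n)$ times in total.*

*Proof.* By Lemma 3.3, every hit edge has an endpoint whose feature vector moved by more than $\xi/2$ in that iteration. Consecutive iterates of phase $t$ have squared distance at most $4D_t$. So each iteration of phase $t$ makes at most $32D_t/\xi^2$ increments, each of size $\kappa t$. By Lemma 3.5,
$$\sum_vo_v\le\Lambda\kappa\,(n+\Gamma/\mu)$$
for some fixed $\Lambda=\mathrm{polylog}\,n$. Take $\kappa$ to be the largest power of two that is at most $\mu/(200\Lambda)$.

Using the final potential $y=y_T$, define
$$\hat y_a=y_a+o_a+\tau_0,\qquad \hat y_b=y_b-o_b. \tag{3}$$
By Lemma 3.2 and (1), $\hat y$ is feasible. Hence $\mathrm{val}(y_T)\le F+\sum_vo_v+n\tau_0$. We also have
$$\Gamma\le\mathrm{val}(y_T)+F/100\qquad\text{and}\qquad\sum_vo_v\le(n\mu+\Gamma)/200 .$$
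Together these give $\Gamma\le1.1F$ and $\sum_vo_v\le F/100$. Thus $\sum_ttD_t=\tilde O(n)$, which bounds the number of increments. ∎

**Lemma 3.7.** *W.h.p., the algorithm stores $\tilde O(n)$ edges in total.*

*Proof.* Let $\lambda_e$ be the maximum load of $e$ at its current cost, taken after Step 2 over all iterations. Every edge has $\lambda_e\le\rho_e$, and every stored edge has $\lambda_e>\rho_e-2\sigma$. We first show that $\tilde O(n)$ bits describe the vector $\lambda$ to within $\sigma$ in every coordinate.

By Cauchy–Schwarz, the total distance traveled by all feature vectors is at most
$$\sum_t2p\sqrt{nD_t}\le2p\Big(n\,(1+\ln T)\sum_ttD_t\Big)^{1/2}=\tilde O(n).$$
Record each feature vector at the start, and again whenever it has moved by more than $\xi/8$ since its last record. This produces $\tilde O(n)$ records. By the Johnson–Lindenstrauss lemma, each record can be replaced by polylogarithmically many bits while preserving all inner products between recorded rows to within $\xi/4$.

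The *description* of a run consists of these compressed records, their vertices and times, and the list of offset increments. It has $b=\tilde O(n)$ bits. It determines all offsets exactly, and it determines the quantities (2) to within $\xi/2$ at all times. By Lemma 3.3, two runs with the same description have vectors $\lambda$ within $\sigma$ of each other.

Choose one representative $\hat\lambda$ for each description that occurs under some assignment of levels. This family of at most $2^b$ vectors depends only on the input. For a representative $\hat\lambda$ and a level $j$, let
$$E_{\hat\lambda,j}=\{e:\hat\lambda_e>\sigma(J+1-j)-3\sigma\}.$$
For the representative of the actual run, this set contains every stored edge of level $j$. It contains no edge of level $j+4$ or higher, since such an edge would have $\lambda_e>\rho_e$.

Let $b'=C(b+\log n)$ for a large constant $C$, and make the levels $b'$-wise independent. Fix a set $E'$ of edges. We use Chernoff bounds for limited independence [SSS95].

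- If $2^{-j}|E'|\le b'/2$, then $E'$ has more than $b'$ edges of level $j$ with probability $2^{-\Omega(b')}$. This case includes every $j>J-4$.
- Otherwise, $E'$ has no edge of level at least $j+4$ with probability $2^{-\Omega(b')}$.

A union bound over the sets $E_{\hat\lambda,j}$ shows that at most $b'$ edges of each level are stored. ∎

*Proof of Proposition 3.1.* Write $y=y_T$. Consider the linear program that maximizes $\mathrm{val}(y')$ over $y'\in[-1,1]^V$, subject to $\tilde c_{ab}+y'_a-y'_b\ge0$ for all stored edges. Let $\nu$ be its optimum.

Any such $y'$, together with all-ones matrices, is an admissible state. Also $g_T\le\Gamma/200\le F/100$. Lemma 3.5(a) with $\varrho=2$ therefore gives
$$\nu\le\mathrm{val}(y)+F/25\le2F .$$

By LP duality and total unimodularity, there is an integral $x\ge0$ on the stored edges with
$$\sum_e\tilde c_ex_e+\sum_v|x(v)-1|=\nu,$$
where $x(v)$ is the total of $x$ on the edges at $v$. We compute $x$ in memory. Let $M$ consist of the edges in the support of $x$ whose endpoints both have $x(v)=1$.

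At most $\nu$ vertices have $x(v)\ne1$. At most $2\nu$ further vertices are adjacent in the support to a vertex with $x(v)\ge2$. So $M$ leaves at most $6F$ vertices unmatched.

Since $\|y\|_\infty\le1$,
$$\sum_{ab}x_{ab}(\tilde c_{ab}+y_a-y_b)\le\nu-\mathrm{val}(y)\le F/25 .$$
Each parenthesis is at least $-\tau_0/8$, and $\sum_ex_e\le2n$. Hence the same sum restricted to $M$ is at most $F/25+n\tau_0/4$. Since $c_e\le\tilde c_e$, the potential (3) satisfies
$$\sum_{e\in M}s_{\hat y}(e)\le F/25+n\tau_0/4+\sum_vo_v+n\tau_0/2\le F/10 .\qquad∎$$

## 4 Algorithms for Shortest Paths

### 4.1 Preliminaries

In this section, lengths are positive, polynomially bounded integers unless stated otherwise. A *shortcut* is a stored edge $uv$ whose length is at least the distance from $u$ to $v$. Adding shortcuts does not change distances. One pass implements one round of Bellman–Ford, so distances up to $R$ can be found in $R$ passes. We use the following offline result.

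**Theorem 4.1 (Bernstein and Wein [BW23]).** *Every digraph with $N$ vertices and positive integer lengths at most $\ell$ has a set of $N\,\mathrm{polylog}(N\ell)$ shortcuts with the following property. After they are added, every reachable pair is joined by a path with $N^{1/3}\mathrm{polylog}(N\ell)$ edges and length at most twice the distance.*

### 4.2 The Algorithm

Fix a large constant $\gamma$ and an integer $h\ge n^{3/7}$. Put
$$b=\lceil\ln n\rceil^\gamma,\qquad N_r=n/b^r,\qquad R_r=h/b^{r/2}.$$
Let $L$ be the first index with $N_L\le n^{3/7}$. Note that $1\le R_{r+1}\le R_r/8$ for $r<L$.

The algorithm maintains disjoint vertex sets called *parts*. All distances $d$ in Sections 4.2 and 4.3 are measured in the subgraph induced by the current part.

> **Shortcut$(h)$**
>
> 1. Put all vertices in one part.
> 2. For $r=0,\dots,L-1$:
>    - (a) Make each vertex a *pivot* with probability $C\ln n/N_{r+1}$. Draw one integer $R$ uniformly from $[R_r,2R_r]$.
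>    - (b) For each pivot $z$, add the shortcut $zv$ whenever $d(z,v)\le3R_r$, and add $vz$ whenever $d(v,z)\le3R_r$. Give each shortcut the corresponding distance as its length.
>    - (c) Let $\mathrm{Out}(z)=\{v:d(z,v)\le R\}$ and $\mathrm{In}(z)=\{v:d(v,z)\le R\}$. Discard each vertex that lies in both balls of one pivot. Split the parts according to which of these balls contain each vertex.
> 3. Rank the vertices randomly. For $0\le j\le R_L$, let $\mathrm{lead}(v,j)$ be the lowest-ranked $z$ with $d(v,z)\le j$. The *cluster* of $z$ consists of the vertices $v$ with $\mathrm{lead}(v,j)=z$ for some $j$.
> 4. Read the subgraphs induced by the clusters in batches, one batch per pass. For each cluster, keep only the shortcuts of Theorem 4.1.

### 4.3 Analyses

Let $Q$ be a path inside one part at the start of level $r$. Define $\mathrm{Near}_r(Q)$ as the set of vertices at distance at most $3R_r$ to or from a vertex of $Q$.

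Suppose $Q$ has length at most $R_r/2$. Call it *finished* if it meets both $\mathrm{In}(z)$ and $\mathrm{Out}(z)$ for some pivot $z$. A finished path can be replaced by two shortcuts through $z$, of total length at most $6R_r$. An unfinished path contains no discarded vertex.

**Lemma 4.2.** *Fix a path $Q$ of length at most $R_r/2$ inside a part at level $r<L$. W.h.p., either $Q$ is finished or $\big|\bigcup_{v\in Q}\mathrm{Near}_{r+1}(v)\big|\le N_{r+1}$.*

*Proof.* Fix $R$, and write $Q=v_0v_1\cdots$. Let $Z$ be the set of vertices $z$ with $d(z,v_i)\le R_r/2$ for some $i$, and let $i(z)$ be the least such index. Say that $z\in Z$ *survives* if it ends up in the same new part as some $v_j$ with $j\ge i(z)$.

Define a tournament on $Z$. For each pair, name its members $z,z'$ so that $i(z)\le i(z')$. If $d(z,z')>R$, then $z$ beats $z'$. Otherwise $z'$ beats $z$.

Suppose $Q$ is unfinished. We claim that a vertex beaten by a pivot does not survive.

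- If a pivot $z$ beats $z'$, then $z'\notin\mathrm{Out}(z)$, while every $v_j$ with $j\ge i(z')$ lies in $\mathrm{Out}(z)$.
- If a pivot $z'$ beats $z$, then $z\in\mathrm{In}(z')$. The path $Q$ meets $\mathrm{Out}(z')$, so it avoids $\mathrm{In}(z')$.

In any tournament, at most $2x$ vertices are beaten by fewer than $x$ others. Take $x=N_{r+1}/4$. W.h.p., each of the other vertices is beaten by a pivot, so at most $N_{r+1}/2$ vertices survive.

Since $3R_{r+1}\le R_r/2$, the survivors include every vertex that reaches $Q$ within distance $3R_{r+1}$ inside a new part. The opposite direction is symmetric. ∎

**Lemma 4.3.** *W.h.p., Shortcut$(h)$ makes $\tilde O(h)$ passes and uses $\tilde O(n)$ space. Fix any path $P$ of length at most $2h$. With probability at least $1/2$, the shortcuts give a path between its endpoints with at most $n^{3/7+3/\gamma}$ edges and length at most $n^{3/\gamma}h$.*

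*Proof. Resources.* Lemma 4.2, applied to single vertices, gives $|\mathrm{Near}_r(v)|\le N_r$ for every remaining vertex at every level. So each vertex is near $O(b\log n)$ pivots, and all searches of level $r$ run together in $O(R_r)$ passes and $\tilde O(n)$ space.

Under a random ranking, the minimum of a fixed nested sequence of sets changes $O(\log n)$ times w.h.p. Each vertex therefore has $O(\log n)$ leaders. They can be computed for $j=1,2,\dots$ with one pass per value, storing only the changes.

Each cluster has at most $N_L$ vertices, so the squares of the cluster sizes sum to $O(N_L\,n\log n)$. Since $N_L^2\le n$, Step 4 needs $O(N_L\log n)$ batches of $O(n)$ edges each. It keeps $\tilde O(n)$ shortcuts, found by exhaustive search.

*Segments.* We follow disjoint subpaths of $P$, called *segments*, starting with $P$ itself. At level $r$ we do three things.

1. Cut at most $4h/R_r$ edges so that every segment has length at most $R_r/2$.
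2. Replace the finished segments by shortcuts.
3. Cut the other segments wherever they pass between new parts. The resulting *children* are the segments of level $r+1$.

Every cut edge is kept as an edge of the final path. Write $a(Q)=|\mathrm{Near}_r(Q)|$. By Lemma 4.2, every segment has $a(Q)\le N_r$.

Call an edge of a segment *reversing* if it leaves an out-ball or enters an in-ball. For a given pivot, an edge of length $\ell$ is reversing with probability $O(\ell/R_r)$ over the choice of $R$. Only $O(b\log n)$ pivots are relevant to each edge. By Markov's inequality, with probability at least $3/4$, at every level the length cuts and reversing edges number at most
$$x_r:=b^{r/2+1}\ln^3n .$$

Divide each unfinished segment $Q$ at its reversing edges into *runs*, and write $a=a(Q)$. Along a run, membership in out-balls only grows and membership in in-balls only shrinks. The children of a run therefore lie in distinct parts. Their number is at most one plus twice the number of pivots in $\mathrm{Near}_r(Q)$, which is $O(\log n)(1+a/N_{r+1})$ w.h.p.

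The near sets of these children are disjoint, and by Lemma 4.2 their total size is at most $\min(a,N_{r+1})$. By Cauchy–Schwarz, the square roots of their sizes sum to $O(\sqrt{a\log n})$.

Let $s_r$ be the number of segments entering level $r$, and let $\Phi_r=\sum_Q\sqrt{a(Q)/N_r}$ over these segments. Each length cut or reversing edge adds one run, whose term in this sum is at most one. Also $a/N_{r+1}\le b\sqrt{a/N_r}$. Hence, for some $\lambda=O(\log n)$,
$$\Phi_{r+1}\le\lambda\sqrt b\,(\Phi_r+x_r),\qquad s_{r+1}\le\lambda\big(s_r+x_r+b(\Phi_r+x_r)\big).$$
Induction gives $\Phi_r\le(2\lambda)^rx_r$ and $s_r\le4b(2\lambda)^rx_r$. Since $(2\lambda)^L\le n^{1/\gamma+o(1)}$, we obtain
$$s_r+x_r\le n^{2/\gamma}b^{r/2}. \tag{4}$$

*The last level.* Cut the segments of level $L$ to length at most $R_L/2$. For such a segment $v_0v_1\cdots$, let $\ell_i$ be the length of its prefix ending at $v_i$. The sets $\{z:d(v_i,z)\le\lfloor R_L\rfloor-\ell_i\}$ are nonempty and decrease with $i$. Their lowest-ranked member changes $O(\log n)$ times w.h.p., and it is always a leader of $v_i$.

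The segment thus splits into $O(\log n)$ subpaths, each inside one cluster. Theorem 4.1 replaces each subpath by $\tilde O(N_L^{1/3})$ edges of at most twice its length.

By (4), the final path has $\tilde O(n^{2/\gamma}\sqrt{n/N_L}\,N_L^{1/3})\le n^{3/7+3/\gamma}$ edges. Its length is at most
$$4h+\sum_{r<L}6R_r\,n^{2/\gamma}b^{r/2}\le n^{3/\gamma}h .\qquad∎$$

**Lemma 4.4.** *Fix constants $\varepsilon,\varepsilon'>0$, and let $h=\lceil n^{3/7+\varepsilon}\rceil$. In $\tilde O(h)$ passes and $\tilde O(n)$ space, we can find shortcuts such that, w.h.p., every reachable pair is joined by a path with at most $h$ edges and length at most $n^{\varepsilon'}$ times the distance.*

*Proof.* We proceed in rounds, each on the graph together with all earlier shortcuts. For each power of two $\Delta\le\mathrm{poly}(n)$, replace every length $\ell$ by $\lceil\ell h/\Delta\rceil$ and run Shortcut$(h)$ independently $O(\log n)$ times. Multiply the lengths of the new shortcuts by $\Delta/h$ and round down. They remain shortcuts because distances are integers.

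A path with at most $h$ edges and length in $(\Delta/2,\Delta]$ has modified length at most $2h$. Apply Lemma 4.3 to a shortest path of at most $h$ edges for each pair. W.h.p., every path with at most $h$ edges can now be replaced by one with at most $n^{3/7+3/\gamma}$ edges, stretching its length by at most $2n^{3/\gamma}$.

If $3/\gamma\le\varepsilon/2$, a round reduces any edge count $j>h$ to at most $2jn^{-\varepsilon/2}$. So $\lceil3/\varepsilon\rceil$ rounds suffice. Choose $\gamma$ large enough that the accumulated stretch is at most $n^{\varepsilon'}$. ∎

### 4.4 Exact Distances

Now let $d$ denote distance in the whole graph, and let $s$ be the source. By adding long edges out of $s$, we may assume that every vertex is reachable.

**Lemma 4.5.** *Fix constants $\varepsilon,c>0$. There is a $\beta=O(n^{2\varepsilon})$ with the following property. Given $D\le n^c$, in $\tilde O(n^{3/7+2\varepsilon})$ passes and $\tilde O(n)$ space we can find w.h.p. an integer function $\varphi\ge0$ such that:*

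- *$\varphi(s)=0$, and $\varphi(v)-\varphi(u)\le\ell(uv)$ for every edge $uv$;*
- *$\varphi(v)\ge D/\beta-1$ whenever $d(s,v)>D/2$.*

*Proof.* Let $K=\lceil n^\varepsilon\rceil$, $I=\lfloor c/\varepsilon\rfloor+1$, and $\alpha=n^{\varepsilon/I}$. Put $\varrho_j=D/(K\alpha)^j$, so that $\varrho_I<1$. We construct integer labelings $\varphi_0,\dots,\varphi_I$, each vanishing only at $s$, with the property
$$d(u,v)\le\varrho_j\quad\Longrightarrow\quad\varphi_j(v)\le\varphi_j(u)+1. \tag{5}$$
Start with $\varphi_0=1$ on all vertices other than $s$.

Given $\varphi_j$, call $\{\varphi_j=i\}$ *slice* $i$, and let $S_i=\{\varphi_j\le i\}$. Apply Lemma 4.4, with stretch $\alpha$, to the subgraph formed by the edges inside slices.

For all slices $i\ge1$ in parallel, grow sets $\emptyset=B_0\subseteq B_1\subseteq\dots\subseteq B_{K-1}$ inside slice $i$. To obtain $B_{x+1}$, give the vertices of $B_x$ the initial value zero. Give every other vertex of the slice the length of its shortest incoming edge from $S_{i-1}$. Run $h$ rounds of Bellman–Ford inside the slice, using the shortcuts, and keep the vertices of value at most $\alpha\varrho_{j+1}$.

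Let $B_K$ be the whole slice. Set $\varphi_{j+1}(v)=K(i-1)+x$, where $x$ is the first index with $v\in B_x$.

For $x<K$, every vertex of $B_x$ is within distance $x\alpha\varrho_{j+1}$ from $S_{i-1}$. Consider a path of length at most $\varrho_{j+1}$ that starts in $S_{i-1}\cup B_x$. All its vertices are within distance $\varrho_j$ from $S_{i-1}$, so by (5) it stays in $S_i$. After its last vertex in $S_{i-1}\cup B_x$, it lies in slice $i$. It therefore ends in $S_{i-1}\cup B_{x+1}$. This proves (5) for $j+1$.

Define $\varphi=\lfloor\omega\varphi_I\rfloor$, where $\omega=D/(2K^{I+1}\alpha^I)$. By construction,
$$K^{I-j}(\varphi_j-1)\le\varphi_I\le K^{I-j}\varphi_j .$$
For an edge $uv$, let $j<I$ be the largest index with $\ell(uv)\le\varrho_j$, or $j=0$ if there is none. Then $\varphi_j(v)\le\varphi_j(u)+1$, and so
$$\omega\big(\varphi_I(v)-\varphi_I(u)\big)\le2\omega K^{I-j}\le\varrho_{j+1}<\ell(uv).$$
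Taking floors preserves the weak inequality because lengths are integers.

If $d(s,v)>D/2$, then $\varphi_1(v)\ge K/2$, and hence $\varphi_I(v)\ge K^I/4$. The claim follows with $\beta=8K\alpha^I$. ∎

*Proof of Theorem 1.2.* First replace every length $\ell$ by $n\ell+1$. All lengths are now positive, shortest paths for the new lengths are shortest for the old ones, and old distances are recovered by dividing by $n$ and rounding down. Let $d$ refer to the new lengths.

Multiply all lengths by $n^4$, and let $D$ be an upper bound on the distances from $s$. Repeatedly apply Lemma 4.5 and replace $\ell(uv)$ by $\ell(uv)+\varphi(u)-\varphi(v)+1$. Lengths remain positive, and they can be evaluated from the stored sum $\Psi$ of the functions $\varphi$.

After each round, $(1-1/\beta)D+n+1$ is a valid new distance bound. After $O(\beta\log n)$ rounds the bound is $O(\beta n)$. The added ones contribute $O(n\beta\log n)$ to any simple path. Thus
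$$|\Psi(v)-n^4d(s,v)|=O(n\beta\log n)<n^4/2,$$
and rounding recovers every distance. One more pass selects a tight incoming edge for each vertex.

The total is $\tilde O(n^{3/7+4\varepsilon})$ passes. Take $\varepsilon=\delta/5$. ∎

## 5 Algorithms for Exact Matching

*Proof of Theorem 1.1.* Add a mirror copy of the graph with its sides exchanged, and join every vertex to its copy by an edge of weight zero. A maximum weight perfect matching of this bipartite graph restricts to an MWM of the input. With $c_e=W-w_e$, where $W$ is the maximum weight, it suffices to find a minimum cost perfect matching.

Let $F$ be a power of two with $F=\Theta(n^{1/21})$. We maintain a feasible potential $y$ and a power of two $\Gamma$ with $\mathrm{OPT}-\mathrm{val}(y)\le\Gamma$. Initially $y=0$ and $\Gamma=\mathrm{poly}(n)$. Each round has two steps.

1. Apply Proposition 3.1 to the costs $(F/\Gamma)\,s_y(e)$, whose optimum is at most $F$. Multiply the resulting potential by $\Gamma/F$ and add it to $y$. The new $y$ is feasible, and we have a matching $M$ with at most $6F$ unmatched vertices and total slack at most $\Gamma/10$.

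2. Temporarily lower the cost of each edge of $M$ by its slack. Complete $M$ by at most $3F$ steps of the Hungarian method. In each step, direct the unmatched edges from $A$ to $B$ with their slacks as lengths, and direct the matched edges from $B$ to $A$ with length zero. Use Theorem 1.2 to find the distances $d$ from the unmatched vertices of $A$. Let $d^*$ be the distance to the nearest unmatched vertex of $B$. Add $\min(d(v),d^*)$ to each $y_v$, and augment along a shortest path to that vertex.

Step 2 keeps $y$ feasible and keeps the matched edges tight for the lowered costs. It ends with a perfect matching $M$ and a potential that is feasible for the original costs, and
$$c(M)-\mathrm{val}(y)\le\Gamma/10 .$$
We may therefore halve $\Gamma$. After the round with $\Gamma=1$, the matching is optimal because the costs are integers.

Each Hungarian step raises $\mathrm{val}(y)$ by at least $d^*$, so the potentials stay polynomially bounded. They are also multiples of one fixed power of two of size $n^{-O(1)}$. Theorem 1.2 therefore applies after scaling.

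There are $O(\log n)$ rounds. Each takes
$$\tilde O\big(\sqrt{n/F}\big)+O\big(Fn^{3/7+\delta/2}\big)=O\big(n^{10/21+\delta/2}\big)$$
passes and $\tilde O(n)$ space. The bound for $k$ streams follows from Section 2. ∎

## 6 Conclusion

Exact weighted bipartite matching and exact directed shortest paths both need polynomially fewer than $\sqrt n$ passes in near-linear space. The two parts of the algorithm are independent. An $n^\eta$-pass shortest path algorithm with $\eta\le1/2$ would give $\tilde O(n^{(1+\eta)/3})$ passes for matching.

Three questions remain open. The first is the correct exponent for either problem. The second is whether the bound extends to general graphs, where the dual has odd-set variables. The third is whether the computation between passes can be made efficient in the same space.

## A Related Algorithms

**Streaming Matching.** A $(1-\varepsilon)$-approximation can be computed in $\tilde O(1/\varepsilon)$ passes [AJJ+22, Ass24]. With pass counts independent of $n$, Chen [Che26] obtains $O(\varepsilon^{-2}\log(1/\varepsilon))$ for weighted general graphs. Approximation requires $\Omega(\log(1/\varepsilon))$ passes [LNNS26], and exact matching requires $\Omega(\log n/\log\log n)$ passes [GO13].

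**The Dual Method.** Stopping a continuous method early and finishing with augmenting paths is the plan of [Mad13, LS20, AMV20], and of [AJJ+22] in streams. Those interior point methods also perturb the instance to permit longer steps. Cost scaling follows [GT89]. Minimization over successive balls is studied in [CJJ+20], and solving on a sample of constraints goes back to [Cla95] and is used for matching in [Ass24]. Our additions are the entropy argument of Lemma 3.4, the repair by vertex offsets, and the bound on all edges ever stored.

**Shortest Paths.** The pivot recursion and its tournament argument come from [Fin18, JLS19], and random search radii from [CFR20]. The leader lists are Cohen's least-element lists [Coh97]. Theorem 4.1 builds on [KP22]. Cutting the recursion short on small subproblems is used in [ABPS26] to reduce parallel depth on non-sparse graphs, where space proportional to the input is available. Here the subproblems are read in batches and compressed to near-linear size. Obtaining exact distances from approximate ones follows [KS97, RHM+23]. Lemma 4.5 is a variant that tolerates polynomial stretch.

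## B Deferred Details: Precision and Working Space

We explain how Find-Potential runs in $\tilde O(n)$ space, and why the errors omitted in Section 3.3 are harmless.

**Potentials.** We keep $y$ on a dyadic grid of spacing $n^{-C}$. After Step 1, we round coordinates in $A$ up and coordinates in $B$ down. This only increases slacks, so it preserves all constraints. It also preserves membership in the ball, whose corners lie on the grid.

**Step 1.** It suffices to find an exactly feasible $z^*$ whose value is within $n^{-C}$ of the minimum. The program has a point that satisfies all stored constraints with inverse-polynomial margin. To obtain it, move $y_{t-1}$ by $r_t$, upward on $A$ and downward on $B$, truncate to $[-1,1]$, and take all-ones matrices. Mixing these matrices slightly with the identity makes them positive definite. Mixing this point into an optimum gives a near-optimal state with inverse-polynomial margin, whose potential we may round to a sufficiently fine grid.

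Fix that potential. Each $X^\tau$ can then be taken to maximize entropy subject to a unit diagonal and slightly tightened lower bounds on the stored entries. By Lagrangian duality, $X^\tau=\exp(\Theta^\tau)$ for a symmetric matrix $\Theta^\tau$ supported on the diagonal and the stored edges.

The margin bounds the off-diagonal entries of $\Theta^\tau$ by $\mathrm{poly}(n)$. The diagonal entries are then bounded too, because $\Theta_{vv}\le\ln X_{vv}=0$ and $(\Theta X)_{vv}\ge-1/e$. Rounding $\Theta^\tau$ to $O(\log n)$ bits per entry and rescaling $\exp(\Theta^\tau)$ to unit diagonal changes the matrix by an arbitrarily small inverse polynomial.

Thus a suitable $z^*$ has a description of $\tilde O(n)$ bits, and we find one by exhaustive search. Entries and entropies of the candidate matrices can be evaluated to inverse-polynomial accuracy in polylogarithmic scratch space. This uses polynomial approximations of polynomial degree and the fact that iterated matrix multiplication is in $\mathrm{NC}^2$.

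**Step 3.** The matrices of $z$ are geometrically weighted averages of earlier solutions $z^*$. They are needed only for the estimates in Step 3. Keeping the last $p$ solutions determines their entries far more accurately than that step requires.

**Errors.** Rounding, inexact minimization, and the factor $(1-\theta)^p$ each contribute an inverse-polynomial additive error. In Lemmas 3.5 and 3.6, these errors are multiplied by fixed polynomial factors, such as $1/\kappa$, $1/\mu$, and $T$, and are summed over polynomially many steps. For sufficiently large constants in the precision and in $p$, their total is below $1/n$. The constants in Lemma 3.6 and Proposition 3.1 absorb this amount.
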